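\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{microtype}
\usepackage{amssymb}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}

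\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimb}{dim_B}
\DeclareMathOperator{\udimb}{\overline{dim}_B}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Dimension of typical hyperbolic sets]{Dimension of typical hyperbolic sets and the Hasselblatt--Schmeling conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A hyperbolic basic set is locally the product of a stable and an unstable slice, but in dimensions higher than two this product structure need not be Lipschitz and the dynamics on the slices need not be conformal. Hasselblatt and Schmeling conjectured that the dimension of the set is nevertheless, at least generically, the sum of the dimensions of its slices. In this article we prove the conjecture in every dimension. For a typical diffeomorphism, in the sense of either Baire category or prevalence, every slice of every basic set has Hausdorff and box dimension equal to the zero of the corresponding singular value pressure, and the Hausdorff and box dimensions of the basic set equal the sum of the two zeros. No bunching, domination or smallness assumption is made. We also show that this sum bounds the upper box dimension for every $C^1$ diffeomorphism, and we construct a six-dimensional horseshoe whose Hausdorff dimension is strictly larger than the sum of the Hausdorff dimensions of its slices, so that genericity cannot be omitted from the conjecture.
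\end{abstract}

\maketitle

\section{Introduction}

A compact invariant set $\Lambda$ of a diffeomorphism $f$ is \emph{hyperbolic} if the tangent bundle over $\Lambda$ has an invariant splitting $E^u\oplus E^s$ in which $E^u$ is uniformly expanded and $E^s$ is uniformly contracted. We call $\Lambda$ a \emph{basic set} if, in addition, it is infinite, transitive, and the largest invariant subset of one of its neighbourhoods. Horseshoes and solenoids are the standard examples. Near each of its points a basic set is homeomorphic to the product of its intersections with the local unstable and stable manifolds of that point, which are called its \emph{slices}. On surfaces the dimension theory of basic sets was settled in the 1980s by McCluskey and Manning \cite{MM} and Palis and Viana \cite{PV}: the dimension of each slice is the zero of a pressure function, Hausdorff and box dimensions agree, and the dimension of $\Lambda$ is the sum of the dimensions of the two slices. The same holds in higher dimensions if $f$ is conformal on $E^u$ and on $E^s$; see \cite{Pesin}.

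Without conformality there are two difficulties. The dimension of a slice depends on how its pieces are aligned, and the dimension of $\Lambda$ can jump under perturbation \cite{BDV}. Moreover, the holonomies which define the product structure are in general only H\"older continuous (see e.g.\ \cite{HW}), so that it is clear neither that different slices have the same dimension nor that dimensions add. Hasselblatt and Schmeling \cite{HS} conjectured in 2004 that, at least generically or under mild hypotheses, the Hausdorff dimension and the upper box dimension of a hyperbolic set are the sums of those of its stable and unstable slices. They proved this for a class of three-dimensional solenoids. Other results for non-conformal solenoids and horseshoes, such as \cite{Bothe, MPR, Simon, SS}, likewise concern maps of a special form in dimension three. The analogous statement for invariant measures is the theorem of Barreira, Pesin, and Schmeling \cite{BPS}. It does not settle the question for sets, since already on surfaces the dimensions of the invariant measures are generically bounded away from the dimension of the horseshoe \cite{MM}.

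The linear model for a slice is a self-affine set. Falconer \cite{Falconer88} showed that the dimension of a typical self-affine set is the zero of the singular value pressure. The equilibrium states of this pressure, whose existence was proved by K\"aenm\"aki \cite{Kaenmaki}, are the natural candidates for measures of full dimension. K\"aenm\"aki and Morris \cite{KM} described them in dimension three and thereby answered a question of Schmeling connected with the solenoids of \cite{HS}, and Bochi and Morris \cite{BM} treated all dimensions. Falconer's formula is now known under explicit hypotheses, by work of B\'ar\'any, Hochman, and Rapaport \cite{BHR} in the plane and of Li, Pan, and Zhang \cite{LPZ} in general. For nonlinear repellers the zero of the singular value pressure is an upper bound for the dimension \cite{Falconer94, Zhang, FS1}. Equality was obtained by Feng and Simon \cite{FS2} for almost all translates of certain iterated function systems, including dominated triangular ones, and by Li, Pan, Tong, and Xu \cite{LPTX} in the plane under non-conformality and irreducibility hypotheses. In these problems there is only one slice and no product structure to consider.

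In this article, we prove the conjecture of Hasselblatt and Schmeling for typical diffeomorphisms of an arbitrary compact manifold. We also compute the dimensions involved: each slice obeys Falconer's formula. The lower bound is obtained from a measure which is not invariant. Its future is governed by an equilibrium state of the singular value function on $E^u$, and its past by an equilibrium state of the singular value function on $E^s$. We avoid the holonomies altogether by estimating the mass of those stable manifolds which pass through an arbitrary small ball of the ambient manifold. The upper bound comes from a covering argument which works from the past and the future at once, and it requires no genericity. Finally, we show by an example that the Hausdorff dimension of a basic set is not always the sum of the Hausdorff dimensions of its slices.

\section{Statement of results}

Throughout, $M$ is a compact connected $C^\infty$ manifold of dimension $d$ without boundary. We embed $M$ in some $\R^D$ and measure distances in the Euclidean norm. If $A$ is an invertible linear map between Euclidean spaces of dimension $e$ with singular values $\alpha_1(A)\ge\cdots\ge\alpha_e(A)$, and $0\le t\le e$, then the \emph{singular value function} is
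\begin{equation}\label{eq:svf}
  \fii^t(A)=\alpha_1(A)\cdots\alpha_k(A)\,\alpha_{k+1}(A)^{t-k},\qquad k=\min\{\lfloor t\rfloor,e-1\}.
\end{equation}
It is submultiplicative in $A$. Let $\Lambda$ be a basic set of $f\in\Diff^1(M)$, and write $A_n(x)=(D_xf^n|E^u_x)^{-1}$ for $x\in\Lambda$. The \emph{unstable singular value pressure} is
\[
  P^u(t)=\sup_\mu\Bigl(h(\mu)+\lim_{n\to\infty}\tfrac1n\int\log\fii^t(A_n(x))\,\mathrm{d}\mu(x)\Bigr),\qquad 0\le t\le\dim E^u,
\]
where $\mu$ ranges over the invariant probability measures on $\Lambda$ and $h$ denotes entropy. This function is continuous and strictly decreasing. It is positive at $0$, and it is not positive at $\dim E^u$ by Ruelle's inequality. We denote its unique zero by $t^u(\Lambda)$. The same construction for $f^{-1}$ defines $t^s(\Lambda)$. For $\eta>0$ put
\[
  W^s_\eta(x)=\{y\in M : |f^jy-f^jx|\le\eta\text{ for all }j\ge0\},
\]
and define $W^u_\eta(x)$ in the same way with $j\le0$. The slices of $\Lambda$ at $x$ are $\Lambda^u(x)=\Lambda\cap W^u_\eta(x)$ and $\Lambda^s(x)=\Lambda\cap W^s_\eta(x)$, where $\eta$ is any sufficiently small positive number.

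We use two notions of typicality. The first is Baire category. The second is a version for diffeomorphisms of the prevalence of Hunt, Sauer, and Yorke \cite{HSY}. Let $\pi$ be the nearest point projection onto $M$ from a compact tubular neighbourhood of $M$. Fix a smooth function $\beta\colon\R^D\to[0,1]$ such that $\beta(x)=1$ for $|x|\le D$ and $\beta(x)=0$ for $|x|\ge2D$. Let $\omega=(\omega_{\ell,\zeta})$ be a family of independent random vectors, uniformly distributed in $[-1,1]^D$, and put
\begin{equation}\label{eq:probe}
  f_\omega(x)=\pi\Bigl(f(x)+c\sum_{\ell=1}^\infty\sum_{\zeta\in\Z^D}2^{-\ell^2}\beta(2^\ell x-\zeta)\,\omega_{\ell,\zeta}\Bigr).
\end{equation}
The series converges in $C^\infty$, uniformly in $\omega$. If $f\in\Diff^r(M)$ and $c>0$ is small, then the maps $f_\omega$ form a compact subset of $\Diff^r(M)$, which shrinks to $f$ as $c\to0$. We say that a set is \emph{prevalent in $\Diff^r(M)$} if, for every $f\in\Diff^r(M)$ and every sufficiently small $c>0$, it contains $f_\omega$ almost surely. Such a set is $C^r$-dense.

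Our main result is the following. It is proved in \S\ref{sec:formula}.

\begin{maintheorem}\label{thm:main}
  There is a set $\GG\subset\Diff^1(M)$, residual in $\Diff^r(M)$ for every $1\le r\le\infty$ and prevalent in $\Diff^r(M)$ for every $2\le r\le\infty$, with the following property. If $f\in\GG$ and $\Lambda$ is any basic set of $f$, then
  \[
    \dimh\Lambda^u(x)=\dimb\Lambda^u(x)=t^u(\Lambda)\quad\text{and}\quad\dimh\Lambda^s(x)=\dimb\Lambda^s(x)=t^s(\Lambda)
  \]
  for every $x\in\Lambda$, and
  \[
    \dimh\Lambda=\dimb\Lambda=t^u(\Lambda)+t^s(\Lambda).
  \]
  Moreover, if $\Lambda_g$ denotes the continuation of $\Lambda$, then $g\mapsto\dimh\Lambda_g$ and $g\mapsto\udimb\Lambda_g$ are continuous at $f$ in the $C^1$ topology.
\end{maintheorem}

The upper and lower bounds are proved by different methods. The upper bounds hold for all diffeomorphisms, and are proved in \S\ref{sec:upper}.

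\begin{maintheorem}\label{thm:upper}
  If $\Lambda$ is a basic set of $f\in\Diff^1(M)$, then $\udimb\Lambda\le t^u(\Lambda)+t^s(\Lambda)$. Furthermore, $\udimb\Lambda^u(x)\le t^u(\Lambda)$ and $\udimb\Lambda^s(x)\le t^s(\Lambda)$ for every $x\in\Lambda$.
\end{maintheorem}

The bound for a single slice is the counterpart of the theorem of Feng and Simon \cite{FS1} on repellers, and like that theorem it rests on the covering method of Douady and Oesterl\'e \cite{DO}. The new point is the bound for the whole set.

For the lower bounds we use the following notion. A Borel probability measure $\nu$ on $M$ is \emph{$t$-spread for $f$} if there are $\eta,C>0$ such that
\begin{equation}\label{eq:spread}
  \nu(\{y : W^s_\eta(y)\cap B(z,r)\ne\emptyset\})\le Cr^t\qquad\text{for all }z\in M\text{ and }r>0.
\end{equation}
Since $z$ is arbitrary, this condition controls all unstable slices at once. It can also be multiplied with the corresponding condition for $f^{-1}$.

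\begin{maintheorem}\label{thm:spread}
  The diffeomorphisms $f$ with the following property form a prevalent subset of $\Diff^2(M)$. For every basic set $\Lambda$ of $f$ and all $t<t^u(\Lambda)$ and $t'<t^s(\Lambda)$, there is a $C^1$-neighbourhood of $f$ such that, for each $g$ in this neighbourhood, $\Lambda_g$ carries a measure which is $t$-spread for $g$ and a measure which is $t'$-spread for $g^{-1}$.
\end{maintheorem}

To prove Theorem \ref{thm:spread} we approximate an equilibrium state by a horseshoe with almost constant expansion rates, as Cao, Pesin, and Zhao \cite{CPZ} did for repellers. In \S\ref{sec:models} we reduce \eqref{eq:spread} to a count of words of one fixed length, which is an open condition; this reduction is a uniform version of the Ledrappier--Young formula \cite{LY}. In \S\ref{sec:random} we show that \eqref{eq:probe} satisfies the condition with high probability. Three earlier ideas lie behind that step: the independent random translations of Jordan, Pollicott, and Simon \cite{JPS}, the perturbation of non-recurrent words by Moreira and Yoccoz \cite{MY} (see also \cite{MS}), and Tsujii's device \cite{Tsujii} of treating many branches simultaneously in order to obtain an estimate valid at every point.

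It follows from the examples of Bedford and McMullen \cite{McMullen} that a slice can have dimension smaller than $t^u(\Lambda)$. Our last result shows that additivity itself can fail. Its proof uses the oscillating measures discovered by Das and Simmons \cite{DS}.

\begin{maintheorem}\label{thm:example}
  Every six-dimensional manifold has a $C^\infty$ diffeomorphism with a basic set $\Lambda$ such that all stable and unstable slices of $\Lambda$ have the same Hausdorff dimension $t$, and $\dimh\Lambda>2t$.
\end{maintheorem}

We collect the known results which we need in \S\ref{sec:prelim}. Theorem \ref{thm:upper} is proved in \S\ref{sec:upper} and Theorem \ref{thm:spread} in \S\ref{sec:models} and \S\ref{sec:random}. We combine them in \S\ref{sec:formula}. The example of Theorem \ref{thm:example} is given in \S\ref{sec:example}, which can be read independently.

\section{Preliminaries}\label{sec:prelim}

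\subsection{Covering numbers}
For a bounded subset $X$ of a finite-dimensional normed space, $N(X,r)$ denotes the least number of sets of diameter at most $r$ which cover $X$. This number changes by a bounded factor if $r$ is multiplied by a constant or if $X$ is replaced by a bi-Lipschitz image. Let $A$ take values in a subspace of $\R^D$, and let $\alpha=\alpha_{k+1}(A)$ with $k$ as in \eqref{eq:svf}. If $X$ is the $\alpha$-neighbourhood in $\R^D$ of the image of the unit ball under $A$, then
\begin{equation}\label{eq:ellipsoid}
  N(X,\alpha)\le C\prod_{i=1}^k\frac{\alpha_i(A)}{\alpha}=C\fii^t(A)\alpha^{-t},
\end{equation}
where $C$ depends only on $D$. Note that $\fii^t(A)\alpha^{-t}\ge1$.

\subsection{Hyperbolic sets}\label{sec:hyp}
The following facts about a basic set $\Lambda$ of $f\in\Diff^1(M)$ are standard; see \cite[Chapters 6 and 18]{KH}. There are $C_0\ge1$, $0<\theta<1$, and $\rho>0$ such that the projections associated with $E^u\oplus E^s$ have norm at most $C_0$, the maps $Df^n|E^s$ and $Df^{-n}|E^u$ have norm at most $C_0\theta^n$ for $n\ge0$, and the following holds. If $x,y\in\Lambda$ and $\delta_j=|f^jx-f^jy|\le\rho$ for $a\le j\le b$, then
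\begin{equation}\label{eq:hyp}
  \delta_j\le C_0\max\{\theta^{j-a}\delta_a,\ \theta^{b-j}\delta_b\}\qquad\text{for }a\le j\le b.
\end{equation}
We take $\eta\le\rho/2$ in the definition of the slices. For every small $\eta>0$, each sufficiently fine two-sided pseudo-orbit in $\Lambda$ is $\eta$-shadowed by a unique orbit in $\Lambda$, which depends continuously on the pseudo-orbit.

Let $\VV$ be the countable family of finite unions of sets from a countable base of $M$. For $V\in\VV$ let $\HH(V)$ be the set of those $f\in\Diff^1(M)$ for which $\Lambda_f=\bigcap_{j\in\Z}f^j(\overline V)$ is contained in $V$ and is a basic set. Every basic set arises in this way. By structural stability $\HH(V)$ is open, and for $g$ near $f$ the set $\Lambda_g$ is the continuation of $\Lambda_f$. It is conjugate to $\Lambda_f$, and the conjugacy and the hyperbolic splitting depend continuously on $g$.

\subsection{Singular value pressure}
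We record three known properties of the pressure. The second is due to Ban, Cao, and Hu \cite[Proposition 2.2]{BCH}.

\begin{lemma}\label{le:pressure}
  Let $\Lambda$ be a basic set of $f\in\Diff^1(M)$ and let $t=t^u(\Lambda)$.
  \begin{enumerate}
    \item There is an ergodic measure $\mu$ on $\Lambda$ with the following property. If $\chi_1>\cdots>\chi_p$ are its positive Lyapunov exponents and $d_1,\ldots,d_p$ their multiplicities, then $h(\mu)=\sum_lc_l\chi_l$ for some numbers $0\le c_l\le d_l$ with $\sum_lc_l=t$.
    \item If $P_n$ is the topological pressure of the continuous function $\log\fii^t(A_n(\cdot))$ with respect to $f^n|\Lambda$, then $\limsup_{n\to\infty}P_n/n\le0$.
    \item The function $g\mapsto t^u(\Lambda_g)$ is upper semi-continuous in the $C^1$ topology.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Entropy is upper semi-continuous because $f|\Lambda$ is expansive, and the limit in the definition of $P^u$ is an infimum. The quantity being maximised is therefore affine in $\mu$ and, after transport by the conjugacies, jointly upper semi-continuous in $(g,\mu)$. This gives (3), and it shows that the supremum $P^u(t)=0$ is attained at an ergodic measure. For this equilibrium state the equation $P^u(t)=0$ is the identity in (1).

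  For (2), let $\nu_n$ be an $f^n$-invariant measure which attains $P_n$ in the variational principle, and let $\mu_n$ be its average under $f$. For fixed $m$, subadditivity gives
  \[
    \tfrac1nP_n\le h(\mu_n)+\tfrac1m\int\log\fii^t(A_m)\,\mathrm{d}\mu_n+O(m/n).
  \]
  It remains to pass to a limit point of $(\mu_n)$ along a subsequence realising the upper limit, and then to let $m\to\infty$.
\end{proof}

\subsection{Approximation by horseshoes}
A \emph{horseshoe} is a totally disconnected basic set. It is conjugate to a transitive subshift of finite type. We use Katok's theorem \cite{Katok} in the form given by Avila, Crovisier, and Wilkinson \cite[Theorem 3.3]{ACW}.

\begin{theorem}\label{thm:katok}
  Let $f\in\Diff^2(M)$, and let $\mu$ be an ergodic measure of positive entropy whose distinct Lyapunov exponents $\chi_i$, of multiplicities $d_i$, are all nonzero. For every $\delta>0$ there is a horseshoe $\Gamma$ in the $\delta$-neighbourhood of the support of $\mu$, with topological entropy greater than $h(\mu)-\delta$, which has a continuous invariant splitting $T_\Gamma M=\bigoplus_iE_i$ with $\dim E_i=d_i$ such that, for some $n\ge1$,
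  \[
    e^{(\chi_i-\delta)n}|v|\le|Df^nv|\le e^{(\chi_i+\delta)n}|v|\qquad\text{for all }i\text{ and all }v\in E_i.
  \]
\end{theorem}

\section{A two-sided covering argument}\label{sec:upper}

In this section, we prove Theorem \ref{thm:upper}. Write $t^u=t^u(\Lambda)$ and $t^s=t^s(\Lambda)$. Let $n$ be large and put $g=f^n$. For $x\in\Lambda$ let $\Phi^u(x)=\fii^{t^u}(A_n(x))$, and let $\alpha^u(x)$ be the singular value $\alpha_{k+1}(A_n(x))$ which appears in \eqref{eq:svf}. Define $\Phi^s$ and $\alpha^s$ in the same way from $f^{-1}$. There is $c_n>0$ such that $c_n\le\alpha^u,\alpha^s\le C_0\theta^n<1$ on $\Lambda$.

\begin{lemma}\label{le:step}
  There is $C_1\ge1$, independent of $n$, and there are $m\ge1$ and $\sigma_0>0$, depending on $n$, with the following property. Suppose that $x'\in\Lambda$, $X\subset\Lambda\cap B(x',\sigma_0)$, $0<\sigma\le\sigma_0$, and $\diam g^j(X)\le C_0\sigma$ for $-m\le j\le1$. Then
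  \[
    N(X,\alpha^u(x')\sigma)\le C_1\Phi^u(x')\alpha^u(x')^{-t^u}.
  \]
  The same holds with $g^{-1}$ in place of $g$ and $s$ in place of $u$.
\end{lemma}

\begin{proof}
  Choose $m$ so that $C_0^3\theta^{mn}\le c_n$, and fix $x\in X$. For $y\in X$ let $v$ be the orthogonal projection of $g^{-m}y-g^{-m}x$ onto the tangent space at $g^{-m}x$. Then $|v|\le C_0\sigma$, and since $g$ is $C^1$,
  \[
    g^jy-g^jx=Dg^{j+m}v+o(\sigma)\qquad\text{for }j\in\{0,1\},
  \]
  uniformly as $\sigma_0\to0$. Split $Dg^mv=w^u+w^s$ along $E^u_x\oplus E^s_x$. By the choice of $m$ we have $|w^s|\le c_n\sigma$. The vector $D_xg\,w^u$ is the unstable component of $Dg^{m+1}v$, so its norm is at most $2C_0^2\sigma$. Hence $w^u$ lies in the image under $A_n(x)$ of the ball of radius $2C_0^2\sigma$. The ellipsoid defined by $A_n(x)$ depends continuously on $x$. If $\sigma_0$ is small, it follows that $X-x$ lies within distance $3c_n\sigma$ of the image under $A_n(x')$ of the ball of radius $2C_0^2\sigma$. Since $c_n\le\alpha^u(x')$, the claim follows from \eqref{eq:ellipsoid}.
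\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
  Fix $\delta>0$. We shrink $\sigma_0$ so that $\Phi^u$ and $\Phi^s$ vary by a factor of at most $2$ on sets of diameter $\sigma_0$, and so that the images of such sets under $f^j$, $|j|\le n$, have diameter at most $\rho$. Partition $\R^D$ into a grid of half-open cubes of diameter $\sigma_0$. In each cube $Q$ which meets $\Lambda$ choose a point of $\Lambda$, and write $\Phi^u(Q)$, $\alpha^u(Q)$, $\Phi^s(Q)$, and $\alpha^s(Q)$ for the values of the four functions at that point.

  We first show that if $n$ was chosen large enough, then
  \begin{equation}\label{eq:sum}
    Z^u=\sum_{a=1}^\infty\ \sum_{Q_0,\ldots,Q_a}\ \prod_{j=0}^{a-1}C_1\Phi^u(Q_j)\alpha^u(Q_j)^\delta<\infty,
  \end{equation}
  where the inner sum is over the sequences of cubes which are visited by $x,gx,\ldots,g^ax$ for some $x\in\Lambda$. Choose one such point for each sequence. Sorting the sequences by the parities of the grid coordinates of their cubes divides these points into $2^{D(a+1)}$ sets, each of which is $(a+1,\sigma_0/\sqrt D)$-separated for $g$. By the definition of topological pressure the inner sum is therefore at most
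  \[
    \bigl(2^{D+1}C_1(C_0\theta^n)^\delta e^{P_n+1}\bigr)^a
  \]
  for all large $a$. By Lemma \ref{le:pressure}(2) the number in parentheses is less than $1$ when $n$ is large. We fix $n$ so that both $Z^u$ and the corresponding sum $Z^s$ for $g^{-1}$ are finite.

  Let $0<r<\sigma_0$. For $x\in\Lambda$ let $Q_j$ be the cube containing $g^jx$, and let $a$ and $b$ be the least positive integers for which
  \[
    \sigma_0\prod_{l=0}^{a-1}\alpha^u(Q_l)\le r\quad\text{and}\quad\sigma_0\prod_{l=0}^{b-1}\alpha^s(Q_{-l})\le r.
  \]
  Both left-hand sides exceed $c_nr$. Divide $\Lambda$ into classes according to $a$, $b$, and $Q_{-b},\ldots,Q_a$. Fix a class, and for $0\le j\le a$ and $0\le i\le b$ put
  \[
    \sigma^u_j=\sigma_0\prod_{l=j}^{a-1}\alpha^u(Q_l)\quad\text{and}\quad\sigma^s_i=\sigma_0\prod_{l=i}^{b-1}\alpha^s(Q_{-l}).
  \]
  Call a subset $X$ of the class an \emph{$(i,j)$-piece} if $\diam g^{-i}(X)\le\sigma^s_i$ and $\diam g^j(X)\le\sigma^u_j$. The class itself is a $(b,a)$-piece. By \eqref{eq:hyp}, an $(i,j)$-piece satisfies
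  \begin{equation}\label{eq:piece}
    \diam g^l(X)\le C_0\max\{\sigma^s_i,\sigma^u_j\}\qquad\text{for }-i\le l\le j.
  \end{equation}

  We now repeatedly shorten the time interval at the end where the diameter bound is larger. Suppose that $i+j>m$, $\sigma^u_j\ge\sigma^s_i$, and $j\ge1$. By \eqref{eq:piece}, Lemma \ref{le:step} applies to $g^{j-1}(X)$ with $\sigma=\sigma^u_j$. It splits $X$ into at most $C_1\Phi^u(Q_{j-1})\alpha^u(Q_{j-1})^{-t^u}$ sets which are $(i,j-1)$-pieces. Symmetrically, if $i+j>m$, $\sigma^s_i\ge\sigma^u_j$, and $i\ge1$, then $X$ splits into $(i-1,j)$-pieces. When neither step is possible, either $i+j\le m$ or the larger of $\sigma^s_i$ and $\sigma^u_j$ has index zero. In both cases \eqref{eq:piece} gives $\diam X\le C_0c_n^{-m}r$. Each index is used at most once and each factor is at least $1$, so the class has been divided into at most
  \[
    \prod_{l=0}^{a-1}\frac{C_1\Phi^u(Q_l)}{\alpha^u(Q_l)^{t^u}}\ \prod_{l=0}^{b-1}\frac{C_1\Phi^s(Q_{-l})}{\alpha^s(Q_{-l})^{t^s}}
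  \]
  sets. Summing over the classes and using \eqref{eq:sum}, we obtain
  \[
    N(\Lambda,C_0c_n^{-m}r)\le Z^uZ^s(c_nr/\sigma_0)^{-t^u-t^s-2\delta}.
  \]
  Since $\delta$ is arbitrary, $\udimb\Lambda\le t^u+t^s$.

  For $\Lambda^u(x)$ we form classes according to $a$ and $Q_0,\ldots,Q_a$ only. All backward iterates of the slice have diameter at most $\rho$. Letting the left endpoint in \eqref{eq:hyp} tend to $-\infty$, we see that a subset $X$ of a class with $\diam g^j(X)\le\sigma^u_j$ satisfies $\diam g^l(X)\le C_0\sigma^u_j$ for all $l\le j$. We can therefore apply Lemma \ref{le:step} for $j=a,\ldots,1$ in turn, which gives $N(\Lambda^u(x),r)\le Z^u(c_nr/\sigma_0)^{-t^u-\delta}$. The stable slices are treated in the same way.
\end{proof}

\section{Almost affine horseshoes}\label{sec:models}

In this section, we give a $C^1$-open condition which guarantees the existence of a spread measure.

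\subsection{Cones}
Suppose that we are given real numbers $\chi_1>\cdots>\chi_p>0>\chi_{p+1}>\cdots>\chi_{p'}$, positive integers $d_1,\ldots,d_{p'}$ with sum $d$, and $\eps>0$ such that any two of $0,\chi_1,\ldots,\chi_{p'}$ differ by more than $10\eps$. We call these data a \emph{spectrum}. For $0\le i<p$ put
\[
  \gamma_i=\chi_{i+1}+3\eps,\qquad e_i=d_1+\cdots+d_i,\qquad J_i=\sum_{l=i+1}^pd_l\chi_l.
\]
Write $v\in\R^d$ as $(v^1,\ldots,v^{p'})$ with $v^l\in\R^{d_l}$, and put
\[
  \|v\|=\max_l|v^l|,\qquad |v|_i^+=\max_{l\le i}|v^l|,\qquad |v|_i^-=\max_{l>i}|v^l|,
\]
with $|v|^+_0=0$. A matrix is \emph{adapted} if it is block diagonal and the singular values of its $l$th block lie in $[e^{\chi_l-\eps},e^{\chi_l+\eps}]$ for every $l$.

There is a constant $C_2=C_2(d)\ge1$ such that, for every $R\ge1$, a set of diameter $1$ in a sum of blocks of total dimension $e$ is a union of at most $C_2R^e$ sets of diameter at most $1/R$. We fix $R>1$ so large that $\gamma_0\log C_2\le\eps\log R$.

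\begin{lemma}\label{le:cones}
  There is $\kappa>0$, depending only on the spectrum, with the following property. Let $v_0,\ldots,v_n$ be vectors of norm at most $1$, and let $B_0,\ldots,B_{n-1}$ be adapted matrices such that $\|v_{j+1}-B_jv_j\|\le\kappa\|v_j\|$ for all $j$. Then
  \begin{enumerate}
    \item $|v_0|^+_i\le\max\{\|v_0\|/R,\ e^{-(\chi_i-2\eps)n}\}$ for $1\le i\le p$,
    \item $|v_n|^-_i\le\max\{|v_n|^+_i,\ e^{(\gamma_i-\eps)n}\|v_0\|\}$ for $0\le i<p$,
    \item $e^{-\gamma_ij}\|v_j\|\le\max\{\|v_0\|,\ e^{-\gamma_in}\}$ for $0\le i<p$ and $0\le j\le n$.
  \end{enumerate}
  If we assume only that $\|v_{j+1}-B_jv_j\|\le\kappa\|v_j\|+\xi$ for some $\xi\ge0$, then
  \begin{equation}\label{eq:localise}
    \|v_j\|\le e^{-\eps\min\{j,n-j\}}+\xi/(1-e^{-\eps})\qquad\text{for }0\le j\le n.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $1\le i\le p$ and $c\in\{1,1/R\}$, and suppose that $|v_j|_i^+\ge c|v_j|_i^-$. Then $\|v_j\|\le|v_j|^+_i/c$, so if $\kappa$ is small enough,
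  \[
    |v_{j+1}|_i^+\ge e^{\chi_i-2\eps}|v_j|_i^+\quad\text{and}\quad|v_{j+1}|_i^-\le e^{\chi_{i+1}+2\eps}|v_j|_i^+/c.
  \]
  Thus the inequality $|v|^+_i\ge c|v|^-_i$ persists at all later times, and $|v|_i^+$ grows by a factor of at least $e^{\chi_i-2\eps}$ at each step. Taking $c=1/R$ gives (1).

  If $0\le i<p$ and $|v_j|_i^+<|v_j|_i^-$, then the same inequality holds at all earlier times. At each of these times $\|v\|=|v|_i^-$ grows by a factor of at most $e^{\chi_{i+1}+\eps}+\kappa\le e^{\gamma_i-\eps}$. This gives (2), and it gives (3) for such $j$. If instead $|v_j|_i^+\ge|v_j|_i^-$, then either $i=0$ and $v_j=0$, or $\|v_j\|=|v_j|_i^+\le e^{-\gamma_i(n-j)}$ because $\chi_i-2\eps\ge\gamma_i$. This completes the proof of (3).

  For the last claim let $0<j<n$. We have
  \[
    |v_j|_p^+\le e^{-9\eps}\bigl(|v_{j+1}|_p^++\kappa\|v_j\|+\xi\bigr)\quad\text{and}\quad|v_j|_p^-\le e^{-9\eps}|v_{j-1}|_p^-+\kappa\|v_{j-1}\|+\xi.
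  \]
  For small $\kappa$ it follows that $\|v_j\|\le e^{-\eps}\max_{|l-j|\le1}\|v_l\|+\xi$, and \eqref{eq:localise} follows by iteration.
\end{proof}

\subsection{Models}
A \emph{model} $\mm$ consists of
\begin{itemize}
  \item a spectrum;
  \item a finite strongly connected directed graph with a distinguished vertex $o$, whose vertex shift has entropy $h>0$;
  \item pairwise disjoint compact sets $U_a\subset M$ and linear maps $\psi_a\colon\R^D\to\R^d$, indexed by the vertices, such that $\psi_a|U_a$ is bi-Lipschitz and $\psi_a(U_a)$ has diameter at most $1$;
  \item an adapted matrix $B_{ab}$ for each edge $ab$.
\end{itemize}
The model \emph{lies in} $V$ if every $U_a$ is contained in $V$. We regard paths in the graph as words whose letters are vertices. A point $z$ \emph{follows} the path $(a_j)$ under $f$ if $f^jz\in U_{a_j}$ for every index $j$ of the path; finite paths are indexed from $0$. We say that $f\in\Diff^1(M)$ \emph{fits} the model if the following two conditions hold, with $\kappa$ as in Lemma \ref{le:cones}:
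\begin{itemize}
  \item[(M1)] $\|\psi_b(fz'-fz)-B_{ab}\psi_a(z'-z)\|\le\kappa\|\psi_a(z'-z)\|$ for every edge $ab$ and all $z,z'\in U_a$;
  \item[(M2)] for every path $(a_j)_{j\in\Z}$ there is a point $z$ such that $f^jz$ lies in the interior of $U_{a_j}$ for all $j$.
\end{itemize}
Let $\OO(\mm)$ be the $C^1$-interior of the set of diffeomorphisms which fit $\mm$. If $f$ fits $\mm$ and $z,z'$ follow the same path, then Lemma \ref{le:cones} applies to the vectors $v_j=\psi_{a_j}(f^jz'-f^jz)$. Finally, with the convention $1/\gamma_{-1}=0$, the \emph{exponent} of the model is
\begin{equation}\label{eq:exponent}
  t(\mm)=\sum_{i=0}^{p-1}\bigl(\min\{h,J_i\}-(2d+3)\eps\bigr)\Bigl(\frac1{\gamma_i}-\frac1{\gamma_{i-1}}\Bigr).
\end{equation}

\begin{lemma}\label{le:model}
  Let $\Lambda$ be a basic set of $f\in\Diff^2(M)$, let $V\supset\Lambda$ be open, and let $t<t^u(\Lambda)$. Then there is a model $\mm$ lying in $V$ such that $f\in\OO(\mm)$ and $t(\mm)>t$.
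\end{lemma}

\begin{proof}
  Let $\mu$ be the measure of Lemma \ref{le:pressure}(1). Its Lyapunov exponents, their multiplicities, and a small $\eps$ form a spectrum. Theorem \ref{thm:katok} with $\delta\le\eps/2$ gives a horseshoe $\Gamma\subset V$ of entropy $h>h(\mu)-\eps$. Define a continuous Riemannian metric on $T_\Gamma M$ by declaring the $E_i$ to be orthogonal and putting
  \[
    |v|_*^2=\sum_{j\in\Z}e^{-2\chi_ij-2\eps|j|}|Df^jv|^2\qquad\text{for }v\in E_i.
  \]
  In this metric the singular values of $Df|E_i$ lie in $[e^{\chi_i-\eps},e^{\chi_i+\eps}]$. By a \emph{frame} at $x\in\Gamma$ we mean a linear isometry from $(T_xM,|\cdot|_*)$ to Euclidean $\R^d$ which carries each $E_i$ to the $i$th block.

  Passing to a higher block presentation, we may partition $\Gamma$ into arbitrarily small compact sets $\Gamma_a$ such that the itineraries of the points of $\Gamma$ are exactly the two-sided paths in a strongly connected graph. Let $U_a\subset V$ be small disjoint compact neighbourhoods of the $\Gamma_a$. Let $\psi_a$ be the orthogonal projection onto the tangent space at a point of $\Gamma_a$, followed by a frame at that point. For an edge $ab$ choose $x\in\Gamma_a\cap f^{-1}\Gamma_b$. When the sets are small, $\psi_a|T_xM$ and $\psi_b|T_{fx}M$ are uniformly close to frames. Let $B_{ab}$ be the matrix of $D_xf$ in these frames, which is adapted. Since $f$ is $C^1$, condition (M1) holds with $\kappa/2$ in place of $\kappa$ once the sets are small enough. It therefore holds in a $C^1$-neighbourhood of $f$. So does (M2), by the structural stability of $\Gamma$.

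  It remains to estimate the exponent. With $c_l$ as in Lemma \ref{le:pressure}(1) we have $\min\{h(\mu),J_i\}\ge\sum_{l>i}c_l\chi_l$. Hence, with $1/\chi_0=0$,
  \[
    \liminf_{\eps\to0}t(\mm)\ge\sum_{i=0}^{p-1}\sum_{l=i+1}^pc_l\chi_l\Bigl(\frac1{\chi_{i+1}}-\frac1{\chi_i}\Bigr)=\sum_{l=1}^pc_l=t^u(\Lambda).\qedhere
  \]
\end{proof}

We will need two covering estimates.

\begin{lemma}\label{le:cover}
  Suppose that $f$ fits $\mm$. Let $X$ be the set of points which follow a path $a_0\cdots a_n$, and let $0\le i<p$. The following hold with a constant $C$ depending only on $\mm$.
  \begin{enumerate}
    \item If $r=e^{-\gamma_in}$, then $N(X,r)\le Cr^{e_i-d}e^{(-J_i+(2d+1)\eps)n}$.
    \item If $0<r\le1$, $Y\subset X$, and $\diam\psi_{a_0}(Y)\le re^{-(\gamma_i-\eps)n}$, then $N(f^n(Y),r)\le Cr^{-e_i}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (1), put $m_*=\lfloor\gamma_in/\log R\rfloor$ and $m_l=\lfloor(\chi_l-2\eps)n/\log R\rfloor$ for $1\le l\le p$. Consider a subset of $\psi_{a_0}(X)$ of diameter at most $R^{-m}$. By Lemma \ref{le:cones}(1), its projection to the $l$th block has diameter at most $R^{-m-1}$ whenever $m<m_l$. The subset is therefore a union of at most
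  \[
    C_2R^{\,d-\sum\{d_l\,:\,l\le p,\ m<m_l\}}
  \]
  sets of diameter at most $R^{-m-1}$. Applying this for $m=0,\ldots,m_*-1$ gives
  \[
    N(\psi_{a_0}(X),R^{-m_*})\le C_2^{m_*}R^{\,dm_*-\sum_{l\le p}d_l\min\{m_*,m_l\}}.
  \]
  The minimum is $m_*$ for $l\le i$ and $m_l$ for $l>i$. Since $C_2^{m_*}\le e^{\eps n}$ and $r\le R^{-m_*}\le Rr$, the claim follows.

  For (2), divide $\psi_{a_n}(f^n(Y))$ into at most $C_2r^{-e_i}$ sets whose projections to the first $i$ blocks have diameter at most $r$. By Lemma \ref{le:cones}(2), these sets have diameter at most $r$.
\end{proof}

\subsection{A condition at a single scale}
Fix a model and put $K=\lceil2\gamma_0/\eps\rceil$. Given $n$, let $k=\lceil n^{1/4}\rceil$. Let $\WW=\WW_n$ be the set of words $\jjj$ of length $n$ such that $\jjj$ begins with $o$, $\jjj o$ is a path, and no word of length $k+1$ occurs twice in $\jjj$. Words of $\WW$ can be concatenated freely.

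By the Perron--Frobenius theorem there are at most $Ce^{hm}$ paths with $m$ letters, and there are at least $C^{-1}e^{hn}$ loops of length $n$ at $o$ when $n$ is a large multiple of the period of the graph. A word with a repeated subword of length $k+1$ is determined by the two starting positions and by the letters outside the later occurrence. There are thus at most $Cn^2e^{h(n-k)}$ such paths. It follows that
\begin{equation}\label{eq:W}
  \#\WW\ge e^{(h-\eps)n}
\end{equation}
for all large multiples $n$ of the period. We consider only such $n$.

For $0\le i<p$ fix a maximal $e^{-\gamma_iKn}$-separated subset of $\psi_o(U_o)$, and let $\BB_i$ be the family of closed balls of radius $2e^{-\gamma_iKn}$ centred at its points. Then $\#\BB_i\le Ce^{d\gamma_0Kn}$, and every subset of $\psi_o(U_o)$ of diameter at most $e^{-\gamma_iKn}$ lies in a member of $\BB_i$. We say that $f\in\OO(\mm)$ is \emph{$n$-sparse} if
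\begin{equation}\label{eq:sparse}
  \#\{\jjj\in\WW : \text{some point of }\psi_o^{-1}(B)\text{ follows }\iii\jjj\}\le e^{(\max\{h-J_i,0\}+(2d+2)\eps)n}
\end{equation}
for all $0\le i<p$, $\iii\in\WW^K$, and $B\in\BB_i$. By compactness, the condition for a given $\jjj$ to be counted in \eqref{eq:sparse} is closed in $f$. The $n$-sparse diffeomorphisms therefore form a $C^1$-open set.

\begin{proposition}\label{pr:spread}
  If $f\in\OO(\mm)$ is $n$-sparse for some $n$, then there is a measure which is $t(\mm)$-spread for $f$ and is carried by points whose whole orbits lie in $\bigcup_aU_a$.
\end{proposition}

\begin{proof}
  By \eqref{eq:localise} with $\xi=0$, the point in (M2) is unique and depends continuously on the path. By compactness there is $\eta>0$ such that, if $y$ is the point associated with $(a_j)_{j\in\Z}$, then every point of $W^s_\eta(y)$ follows $(a_j)_{j\ge0}$. Let $\nu$ be the distribution of $y$ when the path is a two-sided concatenation of independent, uniformly distributed words of $\WW$, one of which starts at time $0$.

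  Fix a ball $B(z,r)$ with $r$ small. The set $\psi_o(B(z,r))$ has diameter at most $e^{-T}$, where $T=\log(1/r)-O(1)$. Let $\mathcal{T}_m$ be the set of words in $\WW^m$ which are followed by some point of $B(z,r)$. For every $m$, the left-hand side of \eqref{eq:spread} is at most $\#\mathcal{T}_m/(\#\WW)^m$.

  Suppose that $m\ge K$ and $mn\le T/\gamma_i$. Let $\jjj_1\cdots\jjj_m\in\mathcal{T}_m$, and let $Y$ be the set of points of $B(z,r)$ which follow $\jjj_1\cdots\jjj_mo$. Since $e^{-T}\le e^{-\gamma_imn}$, Lemma \ref{le:cones}(3) gives
  \[
    \diam\psi_o(f^{(m-K)n}(Y))\le e^{-\gamma_iKn}.
  \]
  This set therefore lies in some $B\in\BB_i$. If $\jjj_1\cdots\jjj_m\jjj\in\mathcal{T}_{m+1}$, then $\jjj$ is counted in \eqref{eq:sparse} for this $B$ and for $\iii=\jjj_{m-K+1}\cdots\jjj_m$. Together with \eqref{eq:W} this shows that
  \[
    \frac{\#\mathcal{T}_{m+1}}{(\#\WW)^{m+1}}\le e^{-(\min\{h,J_i\}-(2d+3)\eps)n}\frac{\#\mathcal{T}_m}{(\#\WW)^m}.
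  \]
  For each $i$ we use this for those $m\ge K$ which satisfy $T/\gamma_{i-1}<mn\le T/\gamma_i$. Multiplying the resulting inequalities and recalling \eqref{eq:exponent}, we find that the left-hand side of \eqref{eq:spread} is at most $Ce^{-t(\mm)T}$, with $C$ independent of $z$ and $r$.
\end{proof}

\section{Random perturbations}\label{sec:random}

In this section, we prove Theorem \ref{thm:spread}. The main step is to show that sparseness is typical. For words of length $n$ we use the terms of \eqref{eq:probe} with $\ell\approx n^{1/3}$. Their supports are small enough to be visited only once by the orbits under consideration, while their amplitudes are only subexponentially small in $n$.

\begin{proposition}\label{pr:random}
  Let $\mm$ be a model and let $(f_\omega)$ be a family of diffeomorphisms of the form \eqref{eq:probe}. Almost surely, if $f_\omega\in\OO(\mm)$ then $f_\omega$ is $n$-sparse for some $n$. The same holds with $f_\omega^{-1}$ in place of $f_\omega$.
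\end{proposition}

\begin{proof}
  We treat $f_\omega$ first. Let $n$ be large and put $\ell=\lceil n^{1/3}\rceil$. Freeze all the variables $\omega_{\ell',\zeta}$ with $\ell'\ne\ell$. Let $\FF$ be the set of maps obtained as the remaining variables vary, and let $\PP$ denote probability with respect to these. The $C^0$-diameter of $\FF$ is $O(2^{-\ell^2})$, and its $C^1$-diameter tends to zero as $n\to\infty$. Hence the probability that $f_\omega\in\OO(\mm)$ but $\FF\not\subset\OO(\mm)$ tends to zero. It is therefore enough to show that
  \begin{equation}\label{eq:goal}
    \PP(f_\omega\text{ is not $n$-sparse})\to0\qquad\text{as }n\to\infty,
  \end{equation}
  uniformly over those frozen values for which $\FF\subset\OO(\mm)$.

  Fix an integer $q$ with $q\eps>(h+d\gamma_0)K$. In what follows, constants and $o(n)$ terms may depend on $\mm$, $q$, and the family $(f_\omega)$, but on nothing else. Fix $0\le i<p$, $\iii\in\WW^K$, and $B\in\BB_i$. A \emph{witness} for $\jjj\in\WW$ is an orbit segment $(z_s)_{0\le s<(K+1)n}$ of a map in $\FF$ such that $\psi_o(z_0)\in B$ and $z_0$ follows $\iii\jjj$. Let $E(\jjj)$ be the event that $f_\omega$ has a witness for $\jjj$. We claim that if $0\le l<q$, $\jjj_1,\ldots,\jjj_l\in\WW$, and $E'=E(\jjj_1)\cap\cdots\cap E(\jjj_l)$, then
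  \begin{equation}\label{eq:claim}
    \sum_{\jjj\in\WW}\PP(E(\jjj)\cap E')\le\Theta\,\PP(E'),\qquad\text{where }\Theta=e^{(\max\{h-J_i,0\}+(2d+1)\eps)n+o(n)}.
  \end{equation}
  Given the claim, the $q$th moment of the left-hand side of \eqref{eq:sparse} is at most $\Theta^q$. By Markov's inequality, \eqref{eq:sparse} then fails with probability at most $e^{-q\eps n+o(n)}$. There are at most $Ce^{(h+d\gamma_0)Kn}$ triples $(i,\iii,B)$, so \eqref{eq:goal} follows from the choice of $q$. We prove the claim in three steps.

  \emph{Step 1: fresh positions.} For $\jjj\in\WW$ write $\jjj[s,s']$ for the subword in positions $s,\ldots,s'$. Let $\DD$ be the set of words of length $k+1$ which occur in $\iii\jjj[0,k]$ or in one of $\iii\jjj_1,\ldots,\iii\jjj_l$. It has at most $q(K+1)n$ elements, and it depends on $\jjj$ only through its first $k+1$ letters. We call a position $j$ with $k\le j\le n-\sqrt n$ \emph{fresh} if neither $\jjj[j-k,j]$ nor $\jjj[j,j+k]$ belongs to $\DD$. In that case, by the definition of $\WW$, each of these two words occurs exactly once in $\iii\jjj$ and does not occur in any of $\iii\jjj_1,\ldots,\iii\jjj_l$. Let $j(\jjj)$ be the first fresh position, and put $j(\jjj)=n$ if there is none. We claim that for each $j$,
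  \begin{equation}\label{eq:count}
    \#\{\jjj\in\WW : j(\jjj)=j\}\le e^{h(n-j)+o(n)}.
  \end{equation}
  Indeed, every position $s<j$ with $k\le s\le n-\sqrt n$ is covered by an occurrence in $\jjj$ of a word of $\DD$. A minimal such cover has multiplicity at most two, so it uses at most $2n/k$ occurrences. Each is specified by its position and by an element of $\DD$. Apart from these we record the first $k+1$ letters and at most $\sqrt n$ further letters. The number of possibilities for the first $j$ letters of $\jjj$ is thus at most $C^{\sqrt n}(Cn^2)^{2n/k}=e^{o(n)}$. There are at most $Ce^{h(n-j)}$ possibilities for the remaining letters, and \eqref{eq:count} follows.

  \emph{Step 2: an independent variable.} Suppose that $j=j(\jjj)<n$ and that $\jjj$ has a witness. Put $m=Kn+j$, and let $Z$ be the set of the points $z_m$ of all witnesses for $\jjj$. Two such witnesses are orbits of maps which differ by $O(2^{-\ell^2})$, so (M1) and \eqref{eq:localise} give
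  \[
    \diam Z\le C\bigl(e^{-\eps\sqrt n}+2^{-\ell^2}\bigr)\le2^{-\ell-1}.
  \]
  We can therefore choose $\zeta\in\Z^D$ so that $\beta(2^\ell x-\zeta)=1$ for all $x\in Z$. Let $S$ be the support of this function. It contains $Z$ and has diameter at most $4D2^{-\ell}$.

  We show that no point of a witness for one of $\jjj_1,\ldots,\jjj_l$ lies in $S$, and that a witness for $\jjj$ lies in $S$ only at time $m$. Let $(z_s)$ be a witness for $\jjj$, let $(z'_s)$ be a witness for any of these words, and suppose that $z'_{m'}\in S$. The maps $f_\omega^{\pm1}$ have a common Lipschitz constant $L\ge2$, so
  \[
    |z_{m+s}-z'_{m'+s}|\le CL^k2^{-\ell}\qquad\text{for }|s|\le k,
  \]
  whenever both points are defined. Since $k=o(\ell)$, this is less than the distance between any two of the sets $U_a$ when $n$ is large. The segment $(z'_s)$ is defined on at least one of the intervals $[m'-k,m']$ and $[m',m'+k]$. The word which it follows therefore contains $\jjj[j-k,j]$ or $\jjj[j,j+k]$, respectively, in that interval. Since $j$ is fresh, this word is $\iii\jjj$, it is none of the earlier words, and $m'=m$.

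  In particular, a witness for one of $\jjj_1,\ldots,\jjj_l$ remains an orbit when $\omega_{\ell,\zeta}$ is changed. Thus $E'$ does not depend on $\omega_{\ell,\zeta}$.

  \emph{Step 3: the probability of a witness.} Now freeze all variables except $\omega_{\ell,\zeta}$, and write $\tau=c2^{-\ell^2}\omega_{\ell,\zeta}$. Let $F\colon M\to\R^D$ be the argument of $\pi$ in \eqref{eq:probe} when $\tau=0$, and let $g=\pi\circ F\in\FF$. By Step 2, every witness for $\jjj$ now satisfies
  \begin{equation}\label{eq:jump}
    z_{m+1}=\pi(F(z_m)+\tau)\quad\text{and}\quad z_{s+1}=g(z_s)\quad\text{for }s\ne m.
  \end{equation}
  Let $X^-$ and $X^+$ be the sets of the points $z_m$ and $z_{m+1}$, respectively, of all witnesses for $\jjj$ as $\tau$ varies. Put $n'=n-j-2$ and $r=e^{-\gamma_in'}$. The points of $X^+$ follow a fixed path with $n'+1$ letters under $g$, so Lemma \ref{le:cover}(1) gives
  \[
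    N(X^+,r)\le Cr^{e_i-d}e^{(-J_i+(2d+1)\eps)n'}.
  \]
  The set $X^-$ is the image under $g^m$ of a set of points which follow a fixed path and are mapped into $B$ by $\psi_o$. Since $\eps K\ge2\gamma_i$ and $m\le(K+1)n$, we have $\diam B=4e^{-\gamma_iKn}\le re^{-(\gamma_i-\eps)m}$ for large $n$. Hence Lemma \ref{le:cover}(2) gives
  \[
    N(X^-,r)\le Cr^{-e_i}.
  \]
  By \eqref{eq:jump}, the event $E(\jjj)$ forces $\tau$ to lie in the difference set $\pi^{-1}(X^+)-F(X^-)$. The fibres of $\pi$ have dimension $D-d$, so $N(\pi^{-1}(X^+),r)\le Cr^{d-D}N(X^+,r)$. As $F$ is Lipschitz, the difference set has Lebesgue measure at most
  \[
    Cr^dN(X^+,r)N(X^-,r)\le Ce^{-J_i(n-j)+(2d+1)\eps n}.
  \]
  The density of $\tau$ is at most $(c2^{-\ell^2})^{-D}=e^{o(n)}$. Integrating over the other variables, and using the last sentence of Step 2, we obtain
  \[
    \PP(E(\jjj)\cap E')\le e^{-J_i(n-j)+(2d+1)\eps n+o(n)}\,\PP(E').
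  \]
  This is trivially true also when $j(\jjj)=n$ or when $\jjj$ has no witness. Multiplying by \eqref{eq:count} and summing over $j$ proves \eqref{eq:claim}.

  For $f_\omega^{-1}$ the witnesses satisfy $z_{s-1}=f_\omega(z_s)$. Steps 1 and 2 are unchanged, and the only transition which depends on $\tau$ is $z_{m-1}=\pi(F(z_m)+\tau)$. We let $X^-$ and $X^+$ consist of the points $z_{m-1}$ and $z_m$. Lemma \ref{le:cover}, applied to $g^{-1}$, gives the same two covering estimates. Now $\tau\in\pi^{-1}(X^-)-F(X^+)$, and the measure of this set satisfies the same bound as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spread}]
  For $V\in\VV$ and rational $t$, let $\OO(V,t)$ be the union of the open sets $\OO(\mm)$ over all models lying in $V$ with $t(\mm)>t$. Since $\Diff^1(M)$ is second countable, countably many of these models have the same union. Choose such a countable collection for each pair $(V,t)$.

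  Let $f\in\Diff^2(M)$. Almost surely, both conclusions of Proposition \ref{pr:random} hold for all the chosen models. Fix such an $\omega$. Let $\Lambda$ be a basic set of $f_\omega$, and choose $V\in\VV$ such that $f_\omega\in\HH(V)$ and $\Lambda=\Lambda_{f_\omega}$. Let $t<t^u(\Lambda)$ be rational. By Lemma \ref{le:model} we have $f_\omega\in\OO(V,t)$. Hence $f_\omega\in\OO(\mm)$ for one of the models chosen for $(V,t)$, and $f_\omega$ is $n$-sparse for some $n$. The same is then true of every $g$ in a $C^1$-neighbourhood of $f_\omega$. By Proposition \ref{pr:spread}, each such $g$ has a $t$-spread measure carried by points whose orbits lie in $V$, that is, by $\Lambda_g$. The same argument applies to $f_\omega^{-1}$.
\end{proof}

\section{The dimension formula}\label{sec:formula}

In this section, we prove Theorem \ref{thm:main}. We first join a past and a future.

\begin{lemma}\label{le:join}
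  Let $\Lambda$ be a basic set of $f\in\Diff^1(M)$. Suppose that $\Lambda$ carries a measure $\nu^+$ which is $t$-spread for $f$ and a measure $\nu^-$ which is $t'$-spread for $f^{-1}$. Then, for every $x\in\Lambda$ and every size of the slices,
  \begin{equation}\label{eq:lower}
    \dimh\Lambda^u(x)\ge t,\qquad\dimh\Lambda^s(x)\ge t',\qquad\dimh\Lambda\ge t+t'.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $\eta>0$ be small enough for \eqref{eq:spread} to hold for both measures. Fix $x\in\Lambda$ and a point $x^+$ in the support of $\nu^+$. By transitivity there are $w\in\Lambda$ and $n\ge2$ such that $w$ is as close as we wish to $x$ and $f^nw$ is as close as we wish to $x^+$. Thus there are neighbourhoods $Y^-$ of $x$ and $Y^+$ of $x^+$ in $\Lambda$ such that, for all $y^\pm\in Y^\pm$, the pseudo-orbit
  \[
    \ldots,f^{-1}y^-,\ y^-,\ fw,\ldots,f^{n-1}w,\ y^+,\ fy^+,\ldots
  \]
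  is $\eta$-shadowed by an orbit in $\Lambda$. This defines a continuous map $\Psi\colon Y^-\times Y^+\to\Lambda$ such that
  \[
    \Psi(y^-,y^+)\in W^u_\eta(y^-)\quad\text{and}\quad f^n\Psi(y^-,y^+)\in W^s_\eta(y^+).
  \]
  Let $L$ be a Lipschitz constant of $f^n$. If $\Psi(y^-,y^+)\in B(z,r)$, then $W^u_\eta(y^-)$ meets $B(z,r)$ and $W^s_\eta(y^+)$ meets $B(f^nz,Lr)$. The first condition involves only $y^-$ and the second only $y^+$.

  The image of $\nu^+|Y^+$ under $\Psi(x,\cdot)$ is therefore a nonzero measure on $\Lambda\cap W^u_\eta(x)$ which gives mass at most $Cr^t$ to each ball of radius $r$. The first inequality in \eqref{eq:lower} follows from the mass distribution principle, and the second follows by symmetry. If we take $x$ in the support of $\nu^-$, then the image of $(\nu^-|Y^-)\times(\nu^+|Y^+)$ under $\Psi$ is a nonzero measure on $\Lambda$ which gives mass at most $Cr^{t+t'}$ to each ball of radius $r$. This proves the third inequality.
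\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  For $V\in\VV$ let $\KK(V,t,t')$ be the $C^1$-interior of the set of those $f\in\HH(V)$ for which $\Lambda_f$ satisfies the conclusion of Lemma \ref{le:join}. Let $\GG$ be the complement of the union of the sets
  \[
    \{f\in\HH(V)\setminus\KK(V,t,t') : t^u(\Lambda_f)\ge t_1\text{ and }t^s(\Lambda_f)\ge t_1'\}
  \]
  over all $V\in\VV$ and all rational $0<t<t_1$ and $0<t'<t_1'$. By Lemma \ref{le:pressure}(3), each of these sets is closed in the open set $\HH(V)$. Hence $\GG$ is a $G_\delta$ subset of $\Diff^1(M)$.

  By Theorem \ref{thm:spread} and Lemma \ref{le:join}, $\GG$ is prevalent in $\Diff^2(M)$, and therefore in $\Diff^r(M)$ for every $r\ge2$. In particular it is $C^r$-dense for these $r$. It is also $C^1$-dense, since $\Diff^2(M)$ is. Thus $\GG\cap\Diff^r(M)$ is residual in $\Diff^r(M)$ for every $1\le r\le\infty$.

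  Let $f\in\GG$, let $\Lambda$ be a basic set of $f$, and let $t<t^u(\Lambda)$ and $t'<t^s(\Lambda)$. By the definition of $\GG$, the inequalities \eqref{eq:lower} hold for $\Lambda_g$ whenever $g$ is $C^1$-close to $f$. Taking $g=f$ and using Theorem \ref{thm:upper} gives the dimension formulas. For all such $g$ we also have
  \[
    t+t'\le\dimh\Lambda_g\le\udimb\Lambda_g\le t^u(\Lambda_g)+t^s(\Lambda_g).
  \]
  The right-hand side is upper semi-continuous in $g$, which proves the continuity statement.
\end{proof}

\subsection{Remarks on exceptional diffeomorphisms}
The proof also gives information about an arbitrary $f\in\Diff^r(M)$ with $r\ge2$. Lemma \ref{le:model} provides models for $f$ and $f^{-1}$, and when $c$ is small these remain valid for every $f_\omega$. Propositions \ref{pr:spread} and \ref{pr:random}, together with Lemma \ref{le:join} and the upper bound, then show that
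\[
  \limsup_{g\to f}\dimh\Lambda_g=t^u(\Lambda)+t^s(\Lambda)
\]
in the $C^r$ topology. Consequently, if $\dimh\Lambda<t^u(\Lambda)+t^s(\Lambda)$, then the Hausdorff dimension is discontinuous at $f$, as it is in the examples of \cite{BDV}.

Our argument does not decide whether a given diffeomorphism belongs to $\GG$. Since it uses bump functions, it says nothing about typicality among real-analytic or polynomial maps. We also do not know whether all unstable slices of an arbitrary basic set have the same Hausdorff dimension.

\section{An example}\label{sec:example}

In the final section, we prove Theorem \ref{thm:example}. We construct a self-affine set $E\subset\R^3$ with $\dimh(E\times E)>2\dimh E$. Das and Simmons \cite{DS} showed that a measure on a self-affine sponge can gain dimension if the frequencies of the maps travel around a loop as the scale varies. We arrange that such a gain occurs on average but cannot occur at all scales. Two measures which oscillate in opposite phases then produce a gain at all scales on the product.

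Let $\Pi=[1,3]\times[-1,1]$. A \emph{curve} is a Lipschitz map $Y=(Y_1,Y_2)\colon[0,\infty)\to\R^2$ such that $Y(0)=0$ and $Y'\in\Pi$ almost everywhere. Given a curve and $0<\eps<1/10$, define
\begin{alignat*}{3}
  X_1(s)&=s+\eps Y_1(s),&\qquad X_2(s)&=s+\eps Y_2(s),&\qquad X_3(s)&=s,\\
  F_1&=\tfrac12X_1-\tfrac1{10}Y_2,&F_2&=\tfrac12X_2+\tfrac1{10}Y_1,&F_3&=\tfrac12X_3+\tfrac1{10}(Y_2-Y_1).
\end{alignat*}
Then $0<F_i'<X_i'$. Let $\tau_i$ be the inverse function of $X_i$, and put $H_Y(T)=\sum_{i=1}^3F_i(\tau_i(T))$. Thus
\[
  H_Y(T)=\tfrac32T+\tfrac1{10}G_Y(T),\qquad G_Y(T)=\bigl(Y_2(T)-Y_2(\tau_1(T))\bigr)-\bigl(Y_1(T)-Y_1(\tau_2(T))\bigr).
\]

\begin{lemma}\label{le:curves}
  If $\eps$ is sufficiently small, then the following hold.
  \begin{enumerate}
    \item Every curve $Y$ satisfies $\liminf_{T\to\infty}H_Y(T)/T\le\tfrac32+\eps/100$.
    \item There are curves $Y^+$ and $Y^-$ such that $H_{Y^+}(T)+H_{Y^-}(T)\ge(3+\eps/25)T$ for all $T>0$.
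  \end{enumerate}
\end{lemma}

\begin{proof}
  Suppose that (1) fails for a sequence $\eps_n\to0$. Then there are curves $Y^n$ such that $G_{Y^n}(T)\ge\eps_nT/10$ for all $T\ge T_n$. Replacing $Y^n(s)$ by $Y^n(T_ns)/T_n$, we may assume that $T_n=1$. Along a subsequence, $Y^n$ converges locally uniformly to a curve $Y$, and the derivatives converge in the weak$^*$ topology of $L^\infty$. Let $\psi\ge0$ be continuous with compact support in $(1,\infty)$. By Fubini's theorem,
  \[
    \frac1{\eps_n}\int\psi(T)\bigl(Y^n_2(T)-Y^n_2(\tau_1(T))\bigr)\,\mathrm{d}T=\int(Y^n_2)'(s)\,\frac1{\eps_n}\int_s^{s+\eps_nY^n_1(s)}\psi(T)\,\mathrm{d}T\,\mathrm{d}s.
  \]
  This converges to $\int\psi Y_1Y_2'$. The other term of $G_{Y^n}$ is treated in the same way. Hence $Y_1Y_2'-Y_2Y_1'\ge s/10$ for almost every $s>1$. Since $s\le Y_1(s)\le3s$, it follows that $(Y_2/Y_1)'\ge1/(90s)$. This is impossible because $|Y_2/Y_1|\le1$.

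  For (2) take $Y^\pm(s)=(2s,0)\pm\tfrac12s(\cos\log s,\sin\log s)$. These are curves, and their second derivatives are $O(1/s)$. Since $T-\tau_i(T)=\eps Y_i(T)+O(\eps^2T)$ for $i\in\{1,2\}$, Taylor's formula gives
  \[
    G_{Y^\pm}(T)=\eps\bigl(Y_1^\pm(Y_2^\pm)'-Y_2^\pm(Y_1^\pm)'\bigr)(T)+O(\eps^2T)=\eps T\bigl(\tfrac14\pm\cos\log T\bigr)+O(\eps^2T).
  \]
  Therefore $H_{Y^+}(T)+H_{Y^-}(T)=(3+\eps/20+O(\eps^2))T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
  Fix $\eps$ as in Lemma \ref{le:curves}. Number the vertices of $\Pi$ by $j\in\{1,2,3,4\}$, and let $x_{ij}$ and $h_{ij}$ be the values of $X_i'$ and $F_i'$ when $Y'$ equals the $j$th vertex. Fix disjoint closed intervals $I_1,\ldots,I_4\subset(0,1)$. Since $h_{ij}<x_{ij}$, for large $m$ we can choose, for each $i$ and $j$, a family of $\lceil e^{mh_{ij}}\rceil$ disjoint closed subintervals of $I_j$ of length $e^{-mx_{ij}}$. A \emph{box of type $j$} is a product of three intervals, the $i$th of which is taken from the family with indices $i,j$. All the boxes are disjoint. Let $S_1,\ldots,S_N$ be the affine maps with positive diagonal linear parts which carry $[0,1]^3$ onto the boxes, and let $E$ be their attractor.

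  A sequence $\jjj=j_1j_2\cdots$ of types determines a curve, whose derivative on $(n-1,n)$ is the $j_n$th vertex of $\Pi$. Write $H_\jjj$ for the function $H_Y$ of this curve. The points of $E$ with type sequence $\jjj$ form a product $E_\jjj$ of three Cantor sets. At stage $n$, the $i$th of these consists of disjoint intervals of length $e^{-mX_i(n)}$, and their number lies between $e^{mF_i(n)}$ and $2^ne^{mF_i(n)}$.

  To bound $\dimh E$ from above, let $T$ be a large integer and use stage $\lceil\tau_i(T)\rceil\le2T$ in the $i$th coordinate. This covers $E_\jjj$ by at most $C2^{6T}e^{mH_\jjj(T)}$ cubes of side $e^{-mT}$. Both the cover and the number $H_\jjj(T)$ depend only on the first $2T$ terms of $\jjj$. Let $u>\tfrac32+\eps/100$. The union of all $E_\jjj$ with $H_\jjj(T)\le uT$ is then covered by at most $C2^{10T}e^{muT}$ cubes of side $e^{-mT}$. By Lemma \ref{le:curves}(1), and because $H_\jjj$ is Lipschitz, every point of $E$ lies in this union for infinitely many integers $T$. Hence
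  \[
    \dimh E\le\frac32+\frac\eps{100}+\frac{10\log2}m.
  \]

  To bound $\dimh(E\times E)$ from below, let $\nu_\jjj$ be the product of the uniform measures on the three factors of $E_\jjj$. An interval of length $e^{-mT}$ meets at most three intervals of stage $\lfloor\tau_i(T)\rfloor$ in the $i$th factor. Thus every cube of side $e^{-mT}$ has $\nu_\jjj$-measure at most $Ce^{-mH_\jjj(T)}$. There are sequences $\jjj^\pm$ whose curves are $Y^\pm(s)+o(s)$. Indeed, by the law of large numbers it suffices to choose the vertices independently, the $n$th one having mean $Y^\pm(n)-Y^\pm(n-1)\in\Pi$. Then $H_{\jjj^\pm}(T)=H_{Y^\pm}(T)+o(T)$. Applying Lemma \ref{le:curves}(2) and the mass distribution principle to $\nu_{\jjj^+}\times\nu_{\jjj^-}$, we obtain
  \[
    \dimh(E\times E)\ge3+\frac\eps{25}.
  \]
  For large $m$ this exceeds $2\dimh E$.

  Finally, define $f(S_ax,y)=(x,S_ay)$ for $x,y\in[0,1]^3$ and $a\in\{1,\ldots,N\}$. This maps finitely many disjoint boxes of $\R^6$ onto disjoint boxes by orientation-preserving affine maps. By the disc theorem it extends to a $C^\infty$ diffeomorphism of $\R^6$ which is the identity outside a compact set, and which can therefore be placed in a chart of any six-dimensional manifold. The set $\Lambda=E\times E$ is a basic set of $f$, conjugate to the full shift on $N$ symbols. Each slice of $\Lambda$ is bi-Lipschitz equivalent to a subset of $E$ with nonempty relative interior. Such a subset contains an affine copy of $E$, so it has Hausdorff dimension $\dimh E$.
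\end{proof}

\end{document}
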